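# Sudakov minoration and convex domination for all log-concave measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a symmetric log-concave random vector. We prove that every random vector whose Laplace transform is at most that of $X$ is dominated by $14X$ in the convex order. We also prove, for all log-concave measures, Latała's Sudakov minoration conjecture and the dual Sudakov conjecture of Mendelson, Milman and Paouris.

## 1. Introduction

Kabluchko, Prochno and Thäle [KPT] determined the typical size, the fluctuations and the large deviations of $\|X\|_q$ for $X$ uniform on an $\ell_p^n$-ball. Their proofs use the Schechtman–Zinn representation of $X$ by independent variables. A general convex body has no such representation. The basic question is then whether the size of an arbitrary norm of $X$ is determined, up to universal constants, by the one-dimensional marginals of $X$.

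For deviations above the mean, Zhang [Z] recently answered this by proving Latała's conjecture on weak and strong moments. We answer it for the mean itself.

Write $\Lambda_X(t)=\log\mathbb E e^{\langle t,X\rangle}$. Write $Y\preceq X$ if $\mathbb E f(Y)\le\mathbb E f(X)$ for all convex $f$. The constants $c,C$ in the following statements are universal.

**Theorem 1 (comparison).** Let $X$ be a symmetric log-concave vector in $\mathbb R^n$. If $Y$ is any random vector with $\Lambda_Y\le\Lambda_X$, then $Y\preceq 14X$.

**Theorem 2 (Sudakov minoration).** Let $X$ be log-concave and $p\ge1$. Let $T\subset\mathbb R^n$ satisfy $|T|\ge e^p$ and $\|\langle t-s,X\rangle\|_{L^p}\ge A$ for all distinct $s,t\in T$. Then
$$\mathbb E\sup_{s,t\in T}\langle t-s,X\rangle\ge cA .$$

Let $Z_p(X)$ be the convex set with support function $t\mapsto\|\langle t,X\rangle\|_{L^p}$.

**Theorem 3 (dual Sudakov minoration).** Let $X$ be log-concave, $p\ge1$, and $K$ a symmetric convex body. Then $Z_p(X)$ is covered by at most $e^{Cp}$ translates of $C\,\mathbb E\|X\|_K\,K$.

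**Corollary 4.** Let $X$ be log-concave, and suppose $\|\langle t,Y\rangle\|_{L^p}\le\|\langle t,X\rangle\|_{L^p}$ for all $t$ and $p\ge1$. Then for every symmetric convex body $K$ and every $p\ge1$,
$$\mathbb E\|Y\|_K^p\le C^p\,\mathbb E\|X\|_K^p,\qquad \mathbb P(Y\notin CK)\le e\,\mathbb P(X\notin K).$$

For $X$ uniform on a convex body $L$, the function $\mathbb P(X\in tK)=|L\cap tK|/|L|$ is the intersection profile studied in [KPT] for $\ell_p$-balls. Corollary 4 shows that its threshold and its upper tail are determined, up to constants, by the intersections of $L$ with slabs.

### Previous results

For Gaussian $X$, Theorem 1 is the subgaussian comparison theorem [vH, ST], a form of Talagrand's majorizing measure theorem [T1]. For the cube it corresponds to the Bednorz–Latała theorem on Bernoulli processes [BL]. Product measures were treated in [T2, HWW]. See [L2] for the problem of characterizing suprema of general log-concave processes.

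Theorem 2 was conjectured in [L1]. It was known for independent coordinates, rotation-invariant laws and $\ell_p$-balls [T2, L1]. Bednorz, Martynek and Meller [BMM] recently announced the unconditional case.

Theorem 3 was conjectured in [MMP], where versions were proved for ellipsoids and, with logarithmic losses, for cubes. Theorem 2 is not a formal consequence of it, because dimension-free duality of metric entropy fails [O2].

### Method and credit

The central result is Theorem 9: a measure of small relative entropy can be moved to a new barycenter at a controlled entropy cost, while its fluctuations grow by a bounded factor in the convex order. Theorem 1 follows by a continuity argument for martingale couplings of least information. Theorem 2 follows by showing that its best constant improves itself.

Two ingredients come from recent work.

- The moment-coordinate method of Section 3 comes from OpenAI's proof of the logarithmic Brunn–Minkowski inequality [O1]; see [LSX] for centered bodies. To my knowledge the operator $\mathsf L(\mathsf L-1)$ and the estimate (3.3) originate there.
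- The interpolation and resampling argument in Lemma 8 is Zhang's [Z], who credits the resampling to [HWW].

We prove both in the forms needed here, so no result from these preprints is assumed.

## 2. Conventions

We use Strassen's theorem: $Y\preceq X$ if and only if some coupling has $\mathbb E[X|Y]=Y$. If $U_i\preceq r_i\xi$ with $r_i>0$, then $U_1+U_2\preceq(r_1+r_2)\xi$, whatever the dependence. If $\xi$ is centered, then $r\xi\preceq r'\xi$ for $0\le r\le r'$. Let $\mathcal C$ be the cone of smooth convex functions with bounded gradient and Hessian. It determines $\preceq$ on integrable vectors.

Let $H(\cdot|\cdot)$ denote relative entropy, $I(\cdot\,;\cdot)$ mutual information, and $b_P$ the barycenter of $P$. For a law $\mu$ with logarithmic Laplace transform $\Lambda$ and its Legendre transform $\Lambda^*$,
$$\mathbb E\,H(\mathrm{law}(U|\omega)\,|\,\mu)=I(U;\omega)+H(\mathrm{law}(U)\,|\,\mu),\qquad \Lambda^*(b_P)\le H(P|\mu).\tag{2.1}$$

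Call a probability $\mu=e^{-V}dx$ *regular* if $V$ is smooth and even and $a\,\mathrm{Id}\le V''\le a'\,\mathrm{Id}$ for some $a,a'>0$. **Until Section 7, $\mu$ is regular.** Then $\Lambda^*(y)\ge a|y|^2/2$. For every $y$ there is an exponential tilt $\mu_y$ with barycenter $y$, and $H(\mu_y|\mu)=\Lambda^*(y)$.

## 3. Convexity in position and logarithmic scale

**Lemma 5.** Let $\nu=e^{-W}dx$ be a centered probability with $W$ smooth and $W''\ge a\,\mathrm{Id}$. There is a smooth convex $\phi$ with $0<\phi''\le a^{-1}\mathrm{Id}$ such that $\nabla\phi$ is a diffeomorphism of $\mathbb R^n$ pushing $e^{-\phi}dy$ to $\nu$.

*Proof.* This is essentially in [F]. Restrict $\nu$ to the ball of radius $j$, normalize and recenter. The resulting law $\nu_j$ has a smooth moment potential $\phi_j$ with $M=\sup\|\phi_j''\|<\infty$ [K]. Caffarelli's contraction theorem [C] gives $M\le\sqrt{M/a}$, so $M\le1/a$.

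Put the minimum of $\phi_j$ at $0$ and let $\tilde\phi_j=\phi_j-\phi_j(0)$. Then $\tilde\phi_j^*\ge0$ and $\int\tilde\phi_j^*d\nu_j\le\int\langle y,\nabla\phi_j\rangle e^{-\phi_j}=n$. So the convex functions $\tilde\phi_j^*$ are uniformly bounded on the unit ball for large $j$. Hence $|y|-C_\nu\le\tilde\phi_j\le|y|^2/2a$, and $\phi_j(0)$ is bounded. A subsequence converges in $C^1_{\rm loc}$ to a potential $\phi$ for $\nu$. Its gradient is the Brenier map between positive densities on $\mathbb R^n$, so Caffarelli's regularity theory [CF] and bootstrapping finish the proof. ∎

**Lemma 6.** Let $\nu$ be as above, let $\psi\in\mathcal C$ satisfy $\psi''\le W''$, and let $h$ be smooth with $h,|\nabla h|\in L^2(\nu)$. Let $\mathrm{Aff}$ be the space of affine functions. Then for $\rho\in\mathbb R$,
$$\mathrm{dist}^2_{L^2(\nu)}(h+\rho\psi,\mathrm{Aff})\le\mathbb E_\nu\langle (W'')^{-1}\nabla h,\nabla h\rangle+\rho^2\,\mathbb E_\nu\langle x,\nabla\psi\rangle .$$

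*Proof.* Expectations are under $\nu$, and repeated indices are summed.

*Step 1: identities.* Let $\chi=\phi^*$ and $\tau=(\chi'')^{-1}$, so $0<\tau\le a^{-1}\mathrm{Id}$. The tensor
$$T_{ijk}=\tau_{kl}\partial_l\tau_{ij}=-\tau_{ia}\tau_{jb}\tau_{kc}\chi_{abc}$$
is totally symmetric. Let $\delta_i=W_i-\partial_i$ be the adjoint of $\partial_i$. Then $\partial_k\delta_i=\delta_i\partial_k+W_{ik}$.

Differentiating the change-of-variables formula $W=\langle x,\nabla\chi\rangle-\chi-\log\det\chi''$ gives $\delta_j\tau_{ij}=x_i$. Define
$$\mathsf Lg=\delta_i(\tau_{ij}\partial_jg)=\langle x,\nabla g\rangle-\mathrm{tr}(\tau g''),\qquad \Gamma(g,g_1)=\langle\tau\nabla g,\nabla g_1\rangle .$$
Since $\tau$ is bounded, integration by parts gives $\mathbb E\,\mathrm{tr}(\tau\psi'')=\mathbb E\langle x,\nabla\psi\rangle$. By the symmetry of $T$,
$$\mathsf L\tau_{ij}=\delta_k(\tau_{il}\partial_l\tau_{jk})=\tau_{ij}-(\tau W''\tau)_{ij}-\partial_k\tau_{il}\,\partial_l\tau_{jk}.\tag{3.1}$$

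For $u\in C_c^\infty$ put $B=\tau u''\tau$, $v_i=\delta_jB_{ij}$ and $f=\delta_iv_i$. Expanding gives $v=\tau\nabla(\mathsf L-1)u$. Hence $f=\mathsf L(\mathsf L-1)u$, and the matrix $(Dv)\tau$ is symmetric. For smooth $g$,
$$\mathbb E[gf]=\mathbb E\langle\nabla g,v\rangle=\mathbb E\,\mathrm{tr}(g''B),\qquad \mathbb Ef^2=\mathbb E\big[W''(v,v)+\mathrm{tr}((Dv)^2)\big].\tag{3.2}$$

*Step 2: the tensor estimate.* We claim that
$$\mathcal Q:=\mathbb E\,\mathrm{tr}(W''B\tau^{-1}B)\le\mathbb E\,\mathrm{tr}((Dv)^2).\tag{3.3}$$
Let $M=\tau u''$ and $S=u''\tau u''$. Pair $\partial_kv_i=\delta_j\partial_kB_{ij}+W_{kj}B_{ij}$ with $M_{ki}$, and pair (3.1) with $S_{ij}$. This gives
$$\mathcal Q=\mathbb E[\mathrm{tr}(M\,Dv)-R_1]=\mathbb E[\mathrm{tr}(M^2)-R_2],$$
where
$$R_1=\partial_jM_{ki}\,\partial_kB_{ij},\qquad R_2=S_{ij}\,\partial_k\tau_{il}\,\partial_l\tau_{jk}+T_{ijk}\,\partial_kS_{ij}.$$
These scalars are invariant under linear changes of coordinates, so we may compute at a point where $\tau=\mathrm{Id}$. Put $U_{ijk}=u_{ijk}$, $\alpha_{ijk}=u_{il}T_{ljk}$ and $\tilde\alpha_{ijk}=\alpha_{jik}$. Then $U\cdot\alpha=U\cdot\tilde\alpha$, and
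$$R_1=(U+\alpha)\cdot(U+\alpha+\tilde\alpha),\qquad R_2=|\alpha|^2+2U\cdot\alpha+\alpha\cdot\tilde\alpha .$$
Thus $2R_1-R_2=\frac12|2U+\alpha+\tilde\alpha|^2\ge0$, and $\mathcal Q\le\mathbb E\,\mathrm{tr}(2M\,Dv-M^2)$. Since $(Dv-M)\tau$ is symmetric, $\mathrm{tr}((Dv-M)^2)\ge0$. This proves (3.3).

*Step 3: the functions $f$ are dense in $\mathrm{Aff}^\perp$.* Let $F\in L^2(\nu)$ be orthogonal to all of them. By ellipticity $F$ is smooth, and $G=(\mathsf L-1)F$ satisfies $\mathsf LG=0$.

Take standard cutoffs $\zeta(x)=\zeta_0(x/R)$ with $R\ge1$. With constants independent of $R$, we have $\Gamma(\zeta)\lesssim R^{-2}$ and $|\mathsf L\zeta|\lesssim1$. Testing $\mathsf LG=0$ against $\zeta^6G$ gives $\mathbb E\zeta^6\Gamma(G)\lesssim R^{-2}\mathbb E\zeta^4G^2$. Therefore
$$\mathbb E\zeta^4G^2=\mathbb E\big[F\big(G\,\mathsf L\zeta^4-2\Gamma(\zeta^4,G)-\zeta^4G\big)\big]\lesssim\|F\|_2\,(\mathbb E\zeta^4G^2)^{1/2}.$$
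Letting $R\to\infty$ shows that $G\in L^2$, and then that $G$ is constant.

Testing $\mathsf LF=F+G$ against $\zeta^2F$ now gives $\mathbb E\Gamma(F)<\infty$. Finally, (3.2) with $g=F$ and $u=\zeta^4F$, followed by Cauchy–Schwarz, gives
$$\mathbb E\,\zeta^4\,\mathrm{tr}((\tau F'')^2)\lesssim R^{-2}\,\mathbb E\Gamma(F)+R^{-4}\,\mathbb EF^2 .$$
So $F$ is affine.

*Step 4: conclusion.* Since $(B-\rho\tau)\tau^{-1}(B-\rho\tau)\ge0$ and $0\le\psi''\le W''$,
$$2\rho\,\mathrm{tr}(\psi''B)\le\rho^2\,\mathrm{tr}(\psi''\tau)+\mathrm{tr}(W''B\tau^{-1}B).$$
Also $2\langle\nabla h,v\rangle\le\langle(W'')^{-1}\nabla h,\nabla h\rangle+W''(v,v)$. By (3.2) and (3.3), $2\mathbb E[(h+\rho\psi)f]-\mathbb Ef^2$ is at most the right side of the lemma. Take the supremum over $f$. ∎

**Proposition 7.** For $\psi\in\mathcal C$, the function
$$\Phi_\psi(y,z,s)=\inf_{P:\,b_P=y}\Big\{H(P|\mu)+\int\psi\big(z+e^s(x-y)\big)\,dP(x)\Big\}$$
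is jointly convex on $\mathbb R^n\times\mathbb R^n\times\mathbb R$.

*Proof.* Let $(y,z,s)$ depend affinely on $t$, and put $U_t(x)=V(x+y)+\psi(z+e^sx)$. By the Gibbs variational principle,
$$\Phi_\psi=-\min_\eta\log\int e^{\langle\eta,x\rangle-U_t(x)}dx .$$
At the minimizer, $\nu\propto e^{\langle\eta,x\rangle-U_t}$ is centered. Differentiating twice, using the implicit function theorem for $\eta$, gives
$$\tfrac{d^2}{dt^2}\Phi_\psi=\mathbb E_\nu\ddot U-\mathrm{dist}^2_{L^2(\nu)}(\dot U,\mathrm{Aff}).$$

Fix $t$. Write $\tilde V(x)=V(x+y)$, $\tilde\psi(x)=\psi(z+e^sx)$, $\rho=\dot s$ and $w=e^{-s}\dot z+\rho x$. Then
$$\dot U=\langle\nabla\tilde V,\dot y\rangle+\langle\nabla\tilde\psi,w\rangle,\qquad \ddot U=\tilde V''(\dot y,\dot y)+\tilde\psi''(w,w)+\rho^2\langle x,\nabla\tilde\psi\rangle .$$
The function $h=\dot U-\rho\tilde\psi$ has gradient $\tilde V''\dot y+\tilde\psi''w$. By Cauchy–Schwarz,
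$$\langle(\tilde V''+\tilde\psi'')^{-1}\nabla h,\nabla h\rangle\le\tilde V''(\dot y,\dot y)+\tilde\psi''(w,w).$$
Lemma 6 now gives $\mathrm{dist}^2(\dot U,\mathrm{Aff})\le\mathbb E_\nu\ddot U$. ∎

## 4. The translation theorem

In this section $P,Q$ are probabilities with $h=H(P|\mu)$ and $q=H(Q|\mu)$ finite. We write $b=b_Q$, and $\xi$ is a centered vector with $b+\xi\sim Q$.

**Lemma 8.** A vector $X\sim P$ can be written as $X=Z+N$, where $Z,N$ are functions of $X$ with
$$\mathbb E\Lambda^*(Z)\le\tfrac52h+\tfrac32q,\qquad N\preceq3\xi .$$

*Proof.* Let $d=(h+q)/2$. If $d=0$, take $Z=0$. Otherwise fix a finitely supported law for a vector $\theta$. Let $R_P(c)$ be the supremum of $\mathbb E\langle\theta,X\rangle$ over couplings with $X\sim P$ and $I(\theta;X)\le c$. Define $R_Q$ in the same way.

Take $X_0\sim Q$ and $X_1\sim P$ with $I(\theta;X_0)\le c$ and $I(\theta;X_1)\le c+4d$. Given $\theta$, couple them by quadratic optimal transport, and let $M=(X_0+X_1)/2$. Displacement convexity of $H(\cdot|\mu)$ [M] and (2.1) give $I(\theta;M)\le c+3d$.

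Draw $\theta'$ afresh from the law of $\theta$ given $M$. Then $\mathbb E\langle\theta',M\rangle=\mathbb E\langle\theta,M\rangle$ and $I(\theta';X_j)\le c+3d$. Hence
$$R_P(c+4d)-R_P(c+3d)\le R_Q(c+3d)-R_Q(c).$$
Summing over $c=0,d,2d,\dots$ gives
$$R_P(\infty)\le R_P(3d)+3\max\mathbb E\langle\theta,\xi\rangle,\tag{4.1}$$
where the maximum is over couplings.

The admissible $Z$ and the admissible $N$ form bounded closed convex subsets of $L^2(P;\mathbb R^n)$, so the sum of these sets is closed. If $X$ is not in the sum, some simple function $\theta=\theta(X)$ satisfies
$$\mathbb E\langle\theta,X\rangle>\sup_Z\mathbb E\langle\theta,Z\rangle+\sup_N\mathbb E\langle\theta,N\rangle .$$
By (2.1), $Z=\mathbb E[X'|\theta]$ is admissible whenever $X'\sim P$ and $I(\theta;X')\le3d$. Also $N=3\mathbb E[\xi|\theta]$ is admissible for every coupling. This contradicts (4.1). ∎

**Theorem 9.**

(a) For every $y$ there is a vector $X'$ with $X'-y\preceq12\xi$ and $H(\mathrm{law}(X')|\mu)\le2\Lambda^*(y)+2q$.

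(b) A vector $X\sim P$ can be coupled with some $\hat X$ so that $X-\hat X\preceq12\xi$ and $I(X;\hat X)\le h+2q$.

*Proof.* Let $G$ be an independent standard Gaussian vector, and let $\xi_\epsilon=\xi+\epsilon G$ for $\epsilon\ge0$. Define
$$\mathcal E(y,r)=\min\{H(\mathrm{law}(X')|\mu):X'-y\preceq r\xi_\epsilon\}.$$
Entropy sublevel sets are compact in $W_1$. So the minimax theorem for inf-compact functions [AE, Ch. 6, §2] gives
$$\mathcal E(y,r)=\sup_{\psi\in\mathcal C}\big[\Phi_\psi(y,0,-\log r)-\mathbb E\psi(\xi_\epsilon)\big].\tag{4.2}$$
By Proposition 7, $\mathcal E$ is jointly convex in $(y,\log r)$. When it is finite, the minimizing law is unique and depends measurably on $y$.

We also have
$$X\sim P,\quad X-\hat X\preceq r\xi_\epsilon\quad\Longrightarrow\quad\mathcal E(b_P,r)\le h+I(X;\hat X).\tag{4.3}$$
To see this, put $y'=\mathbb E[X|\hat X]$ and $z'=(y'-\hat X)/r$. Use the conditional law of $X$ as a competitor in $\Phi_\psi(y',z',-\log r)$, and average. Since $\mathbb Ey'=b_P$ and $\mathbb Ez'=0$, Jensen's inequality, (2.1) and (4.2) give (4.3).

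Call $r$ *good* if $\mathcal E(y,r)\le2\Lambda^*(y)+2q$ for all $y$. Suppose $r$ is good. Since $\mathcal E(b,1)\le q$ and $\Lambda^*$ is even, convexity gives
$$\mathcal E\big(\tfrac45b-\tfrac15z,\;r^{1/5}\big)\le\tfrac65q+\tfrac25\Lambda^*(z).$$

Write $X=Z+N$ as in Lemma 8. Given $X$, draw $X'=\frac45b-\frac15Z+N'$ from the corresponding minimizer, so that $N'\preceq r^{1/5}\xi_\epsilon$. Put $\hat X=4b-5X'$. Then
$$X-\hat X=N+5N'\preceq(3+5r^{1/5})\,\xi_\epsilon,\qquad I(X;\hat X)\le\tfrac65q+\tfrac25\mathbb E\Lambda^*(Z)\le h+2q.\tag{4.4}$$
Taking $P=\mu_y$ and using (4.3), we find that $3+5r^{1/5}$ is good.

If $\epsilon>0$, some $r$ is good, because the centered version of $\mu_y$ is dominated by $G/\sqrt a$ [H]. The infimum $R$ of the good numbers satisfies $R\le3+5R^{1/5}$, so $R<12$. Thus $12$ is good. By (4.2) it remains good at $\epsilon=0$, which is (a). Then (4.4) with $r=12$ and $\epsilon=0$ gives (b). ∎

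**Lemma 10.** Suppose $Q=e^{-\psi}\mu$ with $\psi\in\mathcal C$. Put $g=-\int\nabla\psi\,dQ$ and $J=\int\langle\nabla\psi,x-b\rangle\,dQ$. Then for all $y$,
$$\langle g,y-b\rangle\le2\Lambda^*(y)+q+J\log12 .$$

*Proof.* We have $\Phi_\psi(b,b,0)=\inf_{b_P=b}H(P|Q)=0$. Using the law of $y+\xi$ as a competitor,
$$\Phi_\psi(y,b,s)\le q+\mathbb E[V(y+\xi)-V(b+\xi)]+\mathbb E\psi(b+e^s\xi).$$
At $(y,s)=(b,0)$ the right side vanishes, because $\int\psi\,dQ=-q$. Its gradient there is $(g,J)$, because $\int\nabla(V+\psi)\,dQ=0$. The left side is convex, so
$$\Phi_\psi(y,b,s)\ge\langle g,y-b\rangle+sJ .$$
On the other hand, Theorem 9(a) gives $\Phi_\psi(y,b,-\log12)\le2\Lambda^*(y)+2q+\int\psi\,dQ$. ∎

## 5. The comparison theorem

Let $X\sim\mu$. Let $Y\not\equiv0$ have a finitely supported law $\pi$, with $\Lambda_Y\le\Lambda$. Then $Y$ is centered. We prove $Y\preceq14X$.

Let $L\sim\pi$, and let $E$ be the Euclidean space of mean-zero maps $b:\mathrm{supp}\,\pi\to\mathbb R^n$. Define
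$$\mathcal I(b)=\min\{I(L;X):X\sim\mu,\ \mathbb E[X|L]=b_L\}.$$
This function is convex and lower semicontinuous. Its domain $\mathcal D$ is compact, and on it $\mathcal I$ is at most the Shannon entropy of $\pi$.

Choose a bounded odd map $\zeta$ with $\mathbb E[X\otimes\zeta(X)]=\mathrm{Id}$. For small $b$, use the conditional densities $1+\langle b_l,\zeta\rangle$. This shows that $0\in\mathrm{int}\,\mathcal D$ and that $\mathcal I(b)\le C_{\mu,\pi}\mathbb E|b_L|^2$ near $0$, hence on all of $\mathcal D$.

Let $\epsilon_0\in(0,\infty)$ be the largest $\epsilon$ with $\epsilon Y\preceq X$, that is, with $\epsilon\,\mathrm{id}\in\mathcal D$. For a coupling $\gamma$ of $L$ and $Y$, put $y^\gamma_l=\mathbb E[Y|L=l]$ and $I_\gamma=I(L;Y)$. Since $\Lambda^*\le\Lambda_Y^*$, (2.1) gives
$$\mathbb E\Lambda^*(y_L^\gamma)\le I_\gamma.\tag{5.1}$$
Composing couplings shows that $\epsilon_0y^\gamma\in\mathcal D$. Define
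$$\delta(\epsilon)=\sup_{\gamma:\,I_\gamma>0}\frac{\mathcal I(\epsilon y^\gamma)}{I_\gamma},\qquad0\le\epsilon\le\epsilon_0 .$$
It is finite by (5.1) and the quadratic bounds on $\mathcal I$ and $\Lambda^*$. It is convex and lower semicontinuous, hence continuous, and $\delta(0)=0$.

**Step 1: $\delta(\epsilon_0)\ge1$.** Let $\theta\in E\setminus\{0\}$ be an outer normal to $\mathcal D$ at $\epsilon_0\,\mathrm{id}$. Let $\gamma$ be the coupling in which $\theta_L=\theta_Y$ and $L,Y$ are conditionally independent given this value. Then $I_\gamma$ is the entropy of $\theta_L$, which is positive. Also $\mathbb E\langle\theta_L,y^\gamma_L\rangle=\mathbb E\langle\theta_Y,Y\rangle$.

So every coupling with $\mathbb E[X|L]=\epsilon_0y^\gamma_L$ maximizes $\mathbb E\langle\theta_L,X\rangle$. By Brenier's theorem, $\theta_L$ is then a function of $X$. Hence $I(L;X)\ge I_\gamma$.

**Step 2: if $0<\epsilon<\epsilon_0$ and $\delta(\epsilon)=1/2$, then $\epsilon>1/14$.** Fix $\gamma$, and let $b=\epsilon y^\gamma$ and $i=\mathcal I(b)$. As $b\in\mathrm{int}\,\mathcal D$, there is a subgradient $\theta$ of $\mathcal I$ at $b$. The coupling $(L,X)$ attaining $\mathcal I(b)$ then minimizes $I(L;X)-\mathbb E\langle\theta_L,X\rangle$ among all couplings.

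Its conditional laws are therefore $Q_l=e^{-\psi_l}\mu$, where
$$\psi_l(x)=\Psi(x)-\langle\theta_l,x\rangle+w_l,\qquad\Psi(x)=\log\sum_l\pi_le^{\langle\theta_l,x\rangle-w_l}.$$
Indeed, choose $w$ to minimize $\int\Psi\,d\mu+\sum\pi_lw_l$. Then each $Q_l$ is a probability and $\sum\pi_lQ_l=\mu$. For a coupling with conditional laws $P_l$, the objective equals $\sum\pi_lH(P_l|Q_l)$ plus a constant.

Draw $L'$ from the law of $L$ given $X$, so that $Y-L-X-L'$ is a Markov chain. Then $\nabla\Psi(X)=\mathbb E[\theta_{L'}|X]$. Let $g_l,J_l$ be the quantities of Lemma 10 for $Q_l$. Then $g_L=\theta_L-\mathbb E[\theta_{L'}|L]$, and
$$\bar J:=\mathbb EJ_L=\mathbb E\langle\theta_{L'},X-b_L\rangle=\mathbb E\langle\theta_L-\theta_{L'},b_L\rangle=\mathbb E\langle g_L,b_L\rangle .$$
Apply Lemma 10 to $Q_l$ with $y=b_l/\epsilon$, average over $l$, and use (5.1):
$$(\epsilon^{-1}-1-\log12)\,\bar J\le2I_\gamma+i.\tag{5.2}$$

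Let $\gamma'$ be the law of $(L',Y)$ and $b'=\epsilon y^{\gamma'}$, so that $b'_{L'}=\mathbb E[b_L|L']$. By data processing $I_{\gamma'}\le i$, so $\mathcal I(b')\le i/2$. The subgradient inequality gives
$$\bar J=\mathbb E\langle\theta_L,b_L-b'_L\rangle\ge\mathcal I(b)-\mathcal I(b')\ge i/2 .$$
If $\epsilon\le1/14$, the factor in (5.2) exceeds $21/2$, and we obtain $i\le\frac8{17}I_\gamma$. Since $\gamma$ was arbitrary, this contradicts $\delta(\epsilon)=1/2$.

By Step 1 and continuity, $\delta$ takes the value $1/2$ in $(0,\epsilon_0)$. By Step 2, $\epsilon_0>1/14$. ∎

## 6. Sudakov minoration

Let $X\sim\mu$ and define the norms $|t|_p=\sup\{\langle t,z\rangle:\Lambda^*(z)\le p\}$. By convexity of $\Lambda^*$,
$$|t|_{p'}\le|t|_p\le\frac p{p'}|t|_{p'}\quad(0<p'\le p),\qquad\langle t,z\rangle\le|t|_p\Big(1+\frac{\Lambda^*(z)}p\Big).\tag{6.1}$$
For $p\ge1$, $|t|_p$ is comparable to $\|\langle t,X\rangle\|_{L^p}$ up to universal constants [LW, §3].

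For a finitely supported vector $\theta$ and a law $\nu$, put
$$F_\nu(\theta)=\max_{X'\sim\nu}\mathbb E\langle\theta,X'-b_\nu\rangle,\qquad F=F_\mu,\qquad d_p(\theta)=\inf\{\mathbb E|\theta-\hat\theta|_p:I(\theta;\hat\theta)\le p\}.$$
The maximum is over couplings. The vector $\hat\theta$ and the side information $\omega,\sigma$ below take finitely many values. We write $F(\theta|\omega)$ and $d_p(\theta|\omega)$ for the averages of these quantities over the conditional laws.

The functional $F$ is even and translation invariant, and both $F(\theta|\omega)$ and $F(\mathbb E[\theta|\omega])$ are at most $F(\theta)$. If $u$ is a function of $(\theta,\omega)$ and $I(\theta;\omega)\le p-p'$, the chain rule and (6.1) give
$$d_p(\theta)\le\frac p{p'}\,d_{p'}(\theta-u\,|\,\omega)+\mathbb E|u|_p.\tag{6.2}$$

**Theorem 11.** There is a universal $C$ such that $d_p(\theta)\le CF(\theta)$ for all $p\ge1$.

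Fix $p_0$. Let $\beta$ be the supremum of $d_p(\theta)/F(\theta)$ over $1\le p\le p_0$, **all** regular measures, and all nonconstant $\theta$.

Let $\theta'$ be an independent copy of $\theta$, with both independent of $X$. Selecting whichever has the larger inner product with $X$ gives $F(\theta)\ge\frac12\mathbb E|\langle\theta-\theta',X\rangle|$. Hence
$$d_p(\theta)\le\mathbb E|\theta-\theta'|_p\le CpF(\theta),\tag{6.3}$$
and $\beta<\infty$. We will bound $\beta$ independently of $p_0$, so we may assume it is large. Below, $o(1)$ denotes a universal function of $\beta$ that tends to $0$ as $\beta\to\infty$.

**Lemma 12 (change of measure).** Let $1\le p\le p_0$, and let the support of $\theta$ have $|\cdot|_p$-diameter at most $\rho$. Then for every $\nu$ of finite relative entropy,
$$d_p(\theta)\le168\,\beta\,\big(F_\nu(\theta)+\rho H(\nu|\mu)/p\big).$$

*Proof.* Put $s=F_\nu(\theta)$, $r=H(\nu|\mu)$, $b=b_\nu$, $t=p/\rho$, and let $b+\xi\sim\nu$. We may assume that $\theta$ is centered and nonconstant. Since $d_p(\theta)\le\rho$, we may also assume $s\le\rho$ and $r\le p$.

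Let $\theta_j$ be the values of $\theta$. Kantorovich duality gives weights $w_j$ of mean zero with $\mathbb E\max_j(\langle\theta_j,\xi\rangle-w_j)=s$. Replace this maximum by a slightly larger soft maximum $\psi\in\mathcal C$. Then:

- $\psi\ge0$ and $\mathbb E\psi(\xi)\le2s$;
- $\nabla\psi$ takes values in $\mathrm{conv}\{\theta_j\}$;
- $\mathbb E\langle\theta,N\rangle\le\mathbb E\psi(N)$ for every integrable $N$.

By Prékopa's theorem,
$$G(z_1,z_2)=-\log\int\exp\Big(-t\psi\big(\tfrac{x-z_1}{12}\big)-t\psi\big(\tfrac{z_2-x}{12}\big)\Big)d\mu(x)$$
is convex. It is nonnegative, and $G(z_1,z_2)=G(-z_2,-z_1)$.

Apply Theorem 9(b) to $X_1=-b-\xi$, with $Q=\nu$. We get $\hat X$ with $X_1-\hat X\preceq12\xi$ and $I(X_1;\hat X)\le3r$. Also $-b-X_1=\xi\preceq12\xi$. The Gibbs principle, applied conditionally on $\hat X$, gives $\mathbb EG(\hat X,-b)\le4r+4ts$. Since $\mathbb E\hat X=-b$, convexity and symmetry give
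$$G(0,0)\le G(-b,-b)\le4(r+ts).$$

Let $\Psi(x)=t\psi(x/12)+t\psi(-x/12)$ and $\mu'=e^{G(0,0)-\Psi}\mu$. This measure is regular, and $\int\Psi\,d\mu'\le G(0,0)$. Consequently
$$F_{\mu'}(\theta)\le\frac6t\int\Psi\,d\mu'\le24(s+r/t).$$

It remains to compare the norms of $\mu$ and $\mu'$. Let $\Lambda^*(z)\le p$. By Lemma 8, a vector with law $\mu_z$ equals $Z+N$, where $\mathbb E\Lambda^*(Z)\le4p$ and $N\preceq3\xi$. By (6.1),
$$\mathbb E\psi\big((Z+N)/12\big)\le2s+5\rho/12\le3\rho .$$
The same holds for $-z$. So $\int\Psi\,d\mu_z\le6p$ and $H(\mu_z|\mu')\le7p$. By (2.1) and (6.1), the norm $|\cdot|_p$ of $\mu$ is at most $7$ times that of $\mu'$. Now apply the definition of $\beta$ to $\mu'$. ∎

Fix $\epsilon=10^{-3}$.

**Lemma 13.** Let $2\le p\le p_0$, and let the support of $\theta$ have $|\cdot|_p$-diameter at most $\rho$. Then
$$d_p(\theta)\le(1-\epsilon+o(1))\,\beta F(\theta)+o(1)\,\rho .$$

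*Proof.* Write $F_0=F(\theta)$, and set $q=p\beta^{-2/3}$, $m=\lceil\beta^{1/2}\rceil$ and $\lambda=25/\epsilon$. Call a vector $b$ *deep* if $\Lambda^*(\lambda b)\le q/2$. The deep vectors form a convex set. We use two facts about an arbitrary finitely supported vector $\vartheta$, and we also apply them to conditional laws.

*Prediction.* If $b=b(\vartheta)$ is deep, there is $\omega$, generated from $\vartheta$ with fresh randomness, such that
$$I(\vartheta;\omega)\le q,\qquad\mathbb E\langle\vartheta-\mathbb E[\vartheta|\omega],b\rangle\le\epsilon F(\vartheta).\tag{6.4}$$
To prove this, given $\vartheta$, draw $X'$ from Theorem 9(a) with $Q=\mu$ and $y=\lambda b$. Then $I(\vartheta;X')\le q$ and $X'-\lambda b\preceq12X$, so
$$\lambda\,\mathbb E\langle\vartheta-\mathbb E[\vartheta|X'],b\rangle=\mathbb E\langle\mathbb E[\vartheta|X']-\vartheta,X'-\lambda b\rangle\le24F(\vartheta).$$
Take for $\omega$ a sufficiently fine finite quantization of $X'$.

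*Duality.* With $u$ ranging over functions of $\vartheta$,
$$\max\{\mathbb E\langle\vartheta,X\rangle:X\sim\mu,\ \mathbb E[X|\vartheta]\text{ deep}\}=\min_u\big\{F(\vartheta-u)+\lambda^{-1}\mathbb E|u|_{q/2}\big\}.\tag{6.5}$$
This is the formula for the support function of an intersection of two compact convex sets. Both contain $0$, and one contains it in its interior.

**Case 1.** There are $\omega$ with $I(\theta;\omega)\le mq$ and $u=u(\theta,\omega)$ such that
$$F(\theta-u|\omega)+\lambda^{-1}\mathbb E|u|_{q/2}\le(1-\epsilon)F_0 .$$
Then (6.1) and (6.2) give
$$d_p(\theta)\le\frac p{p-mq}\,\beta(1-\epsilon)F_0+\frac{2\lambda p}qF_0=(1-\epsilon+o(1))\beta F_0 .$$

**Case 2.** There are no such $\omega,u$. We construct $\omega_1,\dots,\omega_m$ successively, with $I(\theta;\omega_k|\omega_{<k})\le q$.

Apply (6.5) conditionally on $\omega_{<k}$. We get $X_k\sim\mu$, independent of $\omega_{<k}$, such that $b_k=\mathbb E[X_k|\theta,\omega_{<k}]$ is deep and $\mathbb E\langle\theta,b_k\rangle\ge(1-\epsilon)F_0$. Generate $\omega_k$ by applying (6.4) to $b_k$, conditionally on $\omega_{<k}$.

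Let $\mu^{(k)}$ be the law of $X_k$ given $\omega_{\le k}$. Its barycenter $z_k=\mathbb E[b_k|\omega_{\le k}]$ is deep, and
$$\mathbb E[\mu^{(k)}\,|\,\omega_{<k}]=\mu,\qquad\mathbb E\langle\theta,z_k\rangle\ge(1-2\epsilon)F_0 .$$

Next apply (6.4) to the deep vector $\mathbb E[\frac1m\sum_kz_k\,|\,\theta]$, obtaining $\omega^*$. Draw $\theta^*$ afresh from the law of $\theta$ given $\omega^*$. Then $\theta^*$ has the law of $\theta$, and $\omega_{\le m}-\theta-\omega^*-\theta^*$ is a Markov chain. Hence
$$\frac1m\sum_k\mathbb E\langle\theta^*,z_k\rangle\ge(1-3\epsilon)F_0,\qquad\sum_kI(\theta^*;\omega_k|\omega_{<k})\le q .$$

Choose $\kappa\in\{1,\dots,m\}$ uniformly and independently. Put $\sigma_0=(\kappa,\omega_{<\kappa})$, and draw $X^*$ afresh from $\mu^{(\kappa)}$. Then $X^*\sim\mu$ is independent of $\sigma_0$, and
$$I(\theta^*;\sigma_0)\le q,\qquad I(\theta^*;X^*|\sigma_0)\le q/m .$$
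The vector $b^*=\mathbb E[X^*|\theta^*,\sigma_0]=\mathbb E[z_\kappa|\theta^*,\sigma_0]$ is deep, and $\mathbb E\langle\theta^*,b^*\rangle\ge(1-3\epsilon)F_0$.

Apply (6.4) to $(\theta^*,b^*)$, conditionally on $\sigma_0$, obtaining $\sigma_1$. Let $\sigma=(\sigma_0,\sigma_1)$, and let $\nu_\sigma$ be the law of $X^*$ given $\sigma$. By data processing and (6.4),
$$I(\theta^*;\sigma)\le2q,\qquad\mathbb EH(\nu_\sigma|\mu)\le q/m,\qquad\mathbb E\langle\mathbb E[\theta^*|\sigma],b_{\nu_\sigma}\rangle\ge(1-4\epsilon)F_0 .$$

Let $\theta^*_\sigma$ have the law of $\theta^*$ given $\sigma$, and couple it optimally with $\nu_\sigma$. Averaging over $\sigma$ gives a coupling of $\theta^*$ with $\mu$, whose value is at most $F_0$. Therefore $\mathbb EF_{\nu_\sigma}(\theta^*_\sigma)\le4\epsilon F_0$.

Now (6.2) and Lemma 12, at level $p'=p-2q$, give
$$d_p(\theta)=d_p(\theta^*)\le\frac p{p'}\,168\,\beta\Big(4\epsilon F_0+\frac{\rho q}{mp'}\Big).$$
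Since $672\epsilon<1-\epsilon$ and $\beta q/(mp)\le\beta^{-1/6}$, the lemma follows. ∎

*Proof of Theorem 11.* For $p\le8/\epsilon$, use (6.3). Let $8/\epsilon<p\le p_0$, and put $M=8\beta F(\theta)/\epsilon$. By the definition of $\beta$ and (6.1), there is $\hat\theta$ with $I(\theta;\hat\theta)\le\epsilon p/4$ and $\mathbb E|\theta-\hat\theta|_p\le M$.

Let $j=\max(1,\lceil|\theta-\hat\theta|_p/M\rceil)$. Then $\mathbb Ej\le2$, so the entropy of $j$ is at most $2$. Thus $\omega=(\hat\theta,j)$ satisfies $I(\theta;\omega)\le\epsilon p/2$. Given $\omega$, the support of $\theta$ has diameter at most $2jM$.

Apply Lemma 13 conditionally at level $(1-\epsilon/2)p$, and use (6.2):
$$d_p(\theta)\le\Big(\frac{1-\epsilon}{1-\epsilon/2}+o(1)\Big)\beta F(\theta).$$
Taking the supremum over $p$, $\mu$ and $\theta$ gives a contradiction if $\beta$ exceeds a universal constant. ∎

## 7. Completion of the proofs

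Let $X$ be symmetric and log-concave, and work in the linear span of its support. Multiply its density by $e^{-|x|^2/k}$, normalize, and convolve with $N(0,\mathrm{Id}/k)$. This gives regular vectors $X_k$ that converge to $X$ in law and with all moments. Moreover $\Lambda_{X_k}\to\Lambda_X$ in $C^2$ on compact subsets of the open set $\{\Lambda_X<\infty\}$.

**Theorem 1.** The hypothesis forces $Y$ into the same span. By taking conditional expectations on finite partitions, we may assume that $Y$ is finitely supported. Then $\ell(t)=\max_{y\in\mathrm{supp}\,Y}\langle t,y\rangle$ satisfies $\Lambda_Y\le\ell\le\Lambda_Y+M$ for some $M$.

Fix $0<\alpha<1$. Choose $R$ with $\alpha(R+M)<R$, and let $S=\{\Lambda_X\le R\}$. For large $k$ we have $\Lambda_{X_k}\ge\alpha\Lambda_X\ge\Lambda_{\alpha Y}$ on $S$, and $\Lambda_{X_k}\ge\alpha(R+M)\ge\alpha\ell$ on $\partial S$. By convexity along rays, $\Lambda_{X_k}\ge\alpha\ell\ge\Lambda_{\alpha Y}$ outside $S$. Section 5 gives $\alpha Y\preceq14X_k$. Let $k\to\infty$, and then $\alpha\to1$. ∎

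**Theorem 2.** We may take $T$ finite. Let $w=\mathbb E\sup_{s,t}\langle t-s,X\rangle$, and suppose first that $X$ is regular. If $p\le4$, two points of $T$ and (6.1) give $w\ge cA$.

If $p>4$, let $\theta$ be uniform on $T$, so that $F(\theta)\le w$. Theorem 11 at level $p/4$ gives $\hat\theta$ with $I(\theta;\hat\theta)\le p/4$ and $\mathbb E|\theta-\hat\theta|_p\le Cw$. By Fano's inequality, the point of $T$ nearest to $\hat\theta$ differs from $\theta$ with probability at least $1/2$. On that event $|\theta-\hat\theta|_p\ge cA$. Hence $w\ge c'A$.

The symmetric case follows by approximation. In general, apply it to $X-X'$, where $X'$ is an independent copy of $X$. Since $|\langle t-s,\mathbb EX\rangle|\le w$, the separation is at least $A-w$, while the expected supremum is at most $2w$. ∎

**Theorem 3.** Let $X\sim\mu$ be regular and $M=\mathbb E\|X\|_K$. Suppose $\Lambda^*(y)\le p$. Theorem 9(a) with $Q=\mu$, and Markov's inequality, give a law $P$ with $H(P|\mu)\le2p$ and $P(y+24MK)\ge1/2$. The inequality $P(B)\log(1/\mu(B))\le H(P|\mu)+\log2$ then gives
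$$\mu(y+24MK)\ge e^{-4p}/4 .$$
By a packing argument, $4e^{4p}$ translates of $48MK$ cover $\{\Lambda^*\le p\}$. This set contains $cZ_p(X)$.

Approximation gives the symmetric case. The general case follows from $Z_p(X)\subset Z_p(X-X')+MK$. ∎

**Corollary 4.** Let $\tilde X=X-X'+U\,\mathbb EX$, with $U$ independent and uniform on $[-2,2]$. This vector is symmetric and log-concave, and $\|\langle t,X\rangle\|_{L^p}\le2\|\langle t,\tilde X\rangle\|_{L^p}$. For an independent random sign $\varepsilon$, comparing even moments gives $\Lambda_{\varepsilon Y}\le\Lambda_{2\tilde X}$. Theorem 1 now gives the moment bound.

For the tail bound, write $\mathbb P(X\notin K)=e^{-p}$. The case $p<1$ is trivial, and $p=\infty$ follows from the moment bound. For $1\le p<\infty$, the Lovász–Simonovits inequality [LS] gives $\mathbb P(X\notin sK)\le e^{-p(s+1)/2}$ for $s\ge1$. Thus $\mathbb E\|X\|_K^p\le3^p$. The moment bound and Markov's inequality finish the proof. ∎
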